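\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\N}{\mathbb N}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\newcommand{\Prob}{\mathbb P}
\newcommand{\1}{\mathbf 1}\newcommand{\nego}{\mathrm{negl}}

\title{\bfseries The Ramsey number of $\{x,x+y,xy\}$\\ is doubly exponential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Moreira proved that every finite coloring of the positive integers contains a monochromatic set $\{x,x+y,xy\}$. We determine how far one has to go to find it. If $r$ is large and $N\ge\exp\exp(r^{64})$, then every $r$-coloring of $\{1,\dots,N\}$ contains such a set, whereas this fails for $N<2^{2^{r-1}}$. The bound is therefore optimal up to the exponent $64$. A doubly exponential bound was previously known only for the pair $\{x+y,xy\}$, by work of Green and Sawhney.
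\end{abstract}

\tableofcontents

\section{Introduction}

Hindman \cite{Hin79} asked whether every finite coloring of $\N=\{1,2,\dots\}$ has a color class containing $\{x,y,x+y,xy\}$. The first result of this kind for any number of colors was the following.

\begin{theorem}[Moreira \cite{Mor17}]
Every finite coloring of $\N$ contains infinitely many monochromatic sets $\{x,x+y,xy\}$.
\end{theorem}

The qualitative theory has advanced quickly since then. Alweiss \cite{Alw24} found a second proof of Moreira's theorem. Hindman's question was answered for two colors by Bowen \cite{Bow25}, and over $\mathbb Q$ by Bowen and Sabok \cite{BS24} and by Alweiss \cite{Alw23}. Richter \cite{Ric25} introduced an analytic approach to the pair $\{x+y,xy\}$. Moreira's triple has since been studied in dense sets by Richter and Tsinas \cite{RTs26}, and in the shifted primes by Richter and Ter\"av\"ainen \cite{RTe26}. A recent preprint of OpenAI \cite{OAI26} proves Hindman's conjecture in full.

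Much less is understood about bounds. Write $[N]=\{1,\dots,N\}$. Let $M(r)$ be the least $N$ such that every $r$-coloring of $[N]$ contains a monochromatic pair $\{x+y,xy\}$ with distinct $x,y>2$. Define $M^*(r)$ in the same way for the triple $\{x,x+y,xy\}$. Richter \cite[Question~7.2]{Ric25} asked for bounds on $M(r)$, and Green and Sawhney \cite{GS25} proved that
\[
\tfrac12(3^r+7)<M(r)\le\exp\exp(r^{50})
\]
for large $r$. Their argument gives no information about the color of $x$. For the triple, the proofs of Moreira and Alweiss are recursive and lead to bounds of at least tower type; see \cite[Section~1.1]{GS25}.

\subsection{Main result}

\begin{theorem}\label{main}
For all sufficiently large $r$,
\[
2^{2^{r-1}}\le M^*(r)\le\exp\exp(r^{64}).
\]
In particular, $\log\log M^*(r)=r^{\Theta(1)}$.
\end{theorem}

To our knowledge, this is the first time that matching numbers of exponentials have been obtained for a pattern containing both $x+y$ and $xy$. We have not tried to optimize the exponent. The lower bound comes from a simple coloring.

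\begin{example}\label{lower}
Let $v_2$ denote the $2$-adic valuation. Give the odd numbers the color $0$, and give an even number $n$ the color $1+\lfloor\log_2v_2(n)\rfloor$. This uses $r$ colors on the integers below $2^{2^{r-1}}$.

If $x$ and $x+y$ are odd, then $xy$ is even. If $1\le v_2(x)\le v_2(y)$, then $v_2(xy)\ge2v_2(x)$, so $x$ and $xy$ have different colors. If $v_2(y)<v_2(x)$, then $v_2(xy)>2v_2(x+y)$, so $x+y$ and $xy$ have different colors. Hence no set $\{x,x+y,xy\}$ is monochromatic.
\end{example}

\subsection{The main ideas}

In \cite{Ric25,GS25}, $y$ is much smaller than $x$, and only the periodic structure of the coloring matters. This breaks down for the triple. Write $e(t)=e^{2\pi it}$. If $\alpha$ is much smaller than $y^{-2}$, then $e(\alpha(x+y)^2)\approx e(\alpha x^2)e(2\alpha xy)$, which is an obstruction of a new kind.

We therefore take $x$ much \emph{smaller} than $y$, but $y$ much more divisible than $x$. The obstructions are then periodic functions and the characters $z\mapsto z^{i\tau}$. The characters force us to run a Schur-type argument, and the resulting configurations have probability only $\exp(-r^{O(1)})$. The Tur\'an--Kubilius inequality has precision about $1/\log\log N$, so using it would cost a third exponential. Three ingredients avoid this loss.

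\begin{enumerate}[label=(\arabic*)]
\item Richter's multiplicative van der Corput inequality \cite[Theorem~5.2]{Ric25}, a relative of the criterion of \cite{DD82,Kat86,BSZ13}, moves one prime between $x$ and $y$. We move many primes at once, in a Poisson model. The error is then exponentially small in a power of $\log\log N$ (Lemma~\ref{vdc}).
\item We choose the sizes of the numbers by a counting version of the Erd\H os--Rado construction of end-homogeneous sets \cite{ER52}. Its losses multiply and are never iterated (Lemma~\ref{positions}).
\item We choose their residues by an entropy argument, in the spirit of \cite{Tao16}. This is what makes the choice of residues compatible with the choice of sizes (Lemma~\ref{residues}).
\end{enumerate}

Several other steps follow known patterns. Averaging over the moved factors to remove their influence on the modulus is a concatenation argument, as in \cite{GS25}. We remove a sieve weight as in \cite{GT10}, and we smooth over Bohr sets as in \cite{Gre05}. Vinogradov's estimate for $\sum z^{i\tau}$ plays the role it has in \cite{MR16}.

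\section{Preliminaries}

Throughout, $r$ is large and implied constants are absolute. The letter $\ell$ always denotes a prime, and $\|t\|$ is the distance from $t$ to $\Z$. An integer is \emph{$A$-rough} if it has no prime factor $\le A$. A quantity is \emph{negligible}, written $\nego$, if it is $O_C(\exp(-r^C))$ for every fixed $C$.

\subsection{Parameters}

The combinatorial parameters are
\[
m=2r+1,\quad J=m^2,\quad L=r^{15},\quad R=2^{rL},\quad \gamma=(2R)^{-m^4},\quad \epsilon=\frac{\gamma}{4J}.
\]
The analytic parameters are
\[
\eta=e^{-r^{26}},\quad \delta=e^{-r^{27}},\quad \kappa_0=\frac1{mr^{30}},\quad w=\lceil e^{r^{61}}\rceil,\quad \delta_1=e^{-r^{62}},\quad s=2^r .
\]
Put $W=w!$. For \emph{levels} $v,v'\in[L]$ with $v<v'$, set
\[
d_v=W^{7^v},\qquad q_v=d_v^5,\qquad q=q_L,\qquad Q_{v,v'}=d_{v'}/d_v^2 .
\]
Comparing exponents gives
\begin{equation}\label{div}
q_{v'-1}\mid Q_{v,v'}\qquad\text{and}\qquad (Q_{v,v'}W)^4W^3\mid q_{v'} .
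\end{equation}
The scales are defined by
\begin{gather*}
\log P_0=e^{r^{63}},\quad \log P_1=e^{r^{60}}\log P_0,\quad P=\lceil P_1^s\rceil,\quad P_2=P_1^{w},\quad Y=P_2^{s^2},\\
\Lambda_1=\frac{10\log Y}{\epsilon},\quad \Lambda_{b+1}=\Big\lceil\frac{100m}{\epsilon}\Big\rceil\Lambda_b\quad(1\le b<m),\quad \Lambda=4\Lambda_m,\quad X=e^{\Lambda}.
\end{gather*}
Since $\log(1/\epsilon)\ll r^{20}$, we have
\begin{equation}\label{sizes}
\frac{\Lambda}{\log P_2}\le e^{O(r^{21})},\qquad \frac{\Lambda}{\log P_0}\le e^{O(r^{61})},\qquad \log q\le e^{O(r^{61})},\qquad \Lambda\le e^{r^{64}} .
\end{equation}
Thus $q=P_0^{o(1)}$, and $P$ and $P_2^s$ are both $Y^{o(1)}$. A negligible quantity remains negligible when multiplied by $\Lambda^{O(J)}$.

\subsection{Random integers}

Let $\theta$ be a non-negative, finitely supported function on the primes, and put $|\theta|=\sum_\ell\theta(\ell)/\ell$. A random integer has \emph{intensity $\theta$} if its $\ell$-adic valuations are independent Poisson variables with means $\theta(\ell)/\ell$. We write $Z_\theta$ for such an integer. Intensities add when independent random integers are multiplied.

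\begin{lemma}\label{poisson}
\begin{enumerate}[label=(\roman*)]
\item $\Prob(Z_\theta=z)\le e^{-|\theta|}z^{-1}\prod_{\ell\mid z}\theta(\ell)$ if $\theta\le1$, with equality for squarefree $z$.
\item If $\theta'>0$ on the support of $\theta$ and $0\le\Phi\le1$, then
\[
\big(\E\,\Phi(Z_\theta)\big)^2\le\exp\Big(\sum_{\ell:\,\theta'(\ell)>0}\frac{(\theta(\ell)-\theta'(\ell))^2}{\theta'(\ell)\,\ell}\Big)\,\E\,\Phi(Z_{\theta'}).
\]
The same holds for independent pairs, with the exponents added.
\item If $\theta\le2$ is supported on primes $\le A$, then $\Prob(Z_\theta>A^s)$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the Poisson probabilities. The density of a Poisson law of mean $\mu$ with respect to one of mean $\mu'$ has second moment $\exp((\mu-\mu')^2/\mu')$, so (ii) follows from Cauchy--Schwarz. For (iii), apply Markov's inequality to $\E Z_\theta^{1/\log A}=\exp(\sum_\ell\theta(\ell)(\ell^{1/\log A}-1)/\ell)\ll1$.
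\end{proof}

We call $\theta_0=\1_{(w,X]}$ the \emph{standard intensity}. By Mertens' theorem,
\begin{equation}\label{standard}
\Prob(Z_{\theta_0}=z)\ll\frac{\log w}{\Lambda z}\,\1_{(z,W)=1}.
\end{equation}

\subsection{Preliminaries from sieve theory}

Since $s$ is much larger than $\log\log X$, Brun's pure sieve is enough for our purposes.

\begin{lemma}\label{sieve}
Let $\mathcal S$ be a set of primes $\le A$, where $P_0\le A\le X$. For $\ell\in\mathcal S$, let $\phi_\ell\colon\Z\to[0,1]$ be $\ell$-periodic and equal to $1$ outside at most $8$ residue classes. Consider an arithmetic progression with at least $A^{3s}$ terms whose difference has no prime factor in $\mathcal S$. The average of $\prod_\ell\phi_\ell$ over this progression is $\prod_\ell\E_{\Z/\ell\Z}\,\phi_\ell+\nego$.
\end{lemma}

\begin{proof}
Expand $\prod_\ell(1-(1-\phi_\ell))$ and keep the terms of degree less than $s$. By the Bonferroni inequalities, the error is at most the $s$-th elementary symmetric function of the $1-\phi_\ell$. Its mean over a full period is at most $(8\sum_{\ell\le X}1/\ell)^s/s!\le e^{-s}$. There are $O(A^s)$ terms of degree at most $s$, each of period at most $A^s$. So averaging over the progression in place of a full period costs $O(A^{-s})$.
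\end{proof}

Let $\mathcal R$ be the set of $P_0$-rough integers in $[P_0^{s^2},P]$, and put $\Omega=\log P/\log P_0\le e^{2r^{60}}$. Applying the lemma on dyadic ranges gives
\begin{equation}\label{BT}
\sum_{z\in\mathcal R,\ z\equiv c\ (\mathrm{mod}\ t)}\frac1z\ll\frac{\Omega}{\varphi(t)}\qquad(t\le P_0^2,\ c\in\Z).
\end{equation}

\subsection{Preliminaries concerning exponential sums}

We need the following estimate. Let $K\ge1$, $0<u\le1$, $N<N'\le2N$ and $|t|\le N^K$. Then, for an absolute $c>0$,
\begin{equation}\label{vino}
\sum_{N<n\le N'}(n+u)^{it}=\int_N^{N'}(x+u)^{it}\,dx+O\big(N^{1-c/K^2}\big).
\end{equation}
For $|t|\le N$ this is van der Corput's lemma \cite[Lemma~4.8]{Tit86}. For $|t|\ge N$ the integral is $O(1)$, and the bound for the sum is Vinogradov's, in the form \cite[Theorem~2]{For02}.

If $\Phi(\lambda)=\int e(\tau\lambda)\,d\mu(\tau)$ for a complex measure $\mu$ on $\R$, put
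\[
\|\Phi\|_*=\int(1+|\tau|/X^2)^{1/2}\,d|\mu|(\tau).
\]
This norm is submultiplicative and invariant under translation and reflection. We call $\Phi$ \emph{tame} if $\|\Phi\|_\infty\ll1$ and $\|\Phi\|_*\le\exp\exp(O(r^{62}))$. If $\Phi$ is tame then so is $1-\Phi$. A product of $\exp(O(r^{62}))$ tame functions with values in $[0,1]$ is tame.

\begin{lemma}\label{sampling}
Let $A\in\{P_0,P_2\}$, let $I\subseteq[s^2\log A,\Lambda]$ be an interval, let $(c,q)=1$, and let $\Phi$ be tame. Then
\[
q\sum_{\substack{z\ A\text{-rough},\ \log z\in I\\ z\equiv c\ (\mathrm{mod}\ q)}}\frac{\Phi(\log z)}z=\prod_{w<\ell\le A}\Big(1-\frac1\ell\Big)\int_I\Phi(\lambda)\,d\lambda+\nego .
\]
\end{lemma}

\begin{proof}
Let $d$ be a product of at most $s$ distinct primes from $(w,A]$, and put $\xi=\exp(-\exp(r^{63}/2))$. We claim that
\[
qd\sum_{\substack{\log z\in I\\ z\equiv c\ (\mathrm{mod}\ q),\ d\mid z}}\frac{e(\tau\log z)}z=\int_Ie(\tau\lambda)\,d\lambda+O\big(\xi(1+|\tau|/X^2)^{1/2}\big).
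\]
For $|\tau|>X^3$ this is trivial. Otherwise write $z=qd(n+u)$, so that $n\ge P_0$. Apply \eqref{vino} on dyadic ranges, with $K\ll\Lambda/\log P_0$, and use partial summation and \eqref{sizes}. This proves the claim.

Now expand the indicator function of the rough numbers as in Lemma~\ref{sieve}. In the main terms, integrate the claim against $\mu$. Since $\sum_d1/d\ll\Lambda$ and $\xi\|\Phi\|_*$ is negligible, so is the total error. For the remainder term, use $\|\Phi\|_\infty\ll1$ and the claim with $\tau=0$.
\end{proof}

\section{The structure theorem}

Fix $N\ge X$ and a coloring $\chi\colon[N]\to[r]$, extended by $0$ to the other integers. By \eqref{sizes}, it suffices to find a monochromatic set $\{x,x+y,xy\}$ with $y>x>2$. Our solutions have the form
\begin{equation}\label{shape}
x=d_va,\qquad y=d_vQn,\qquad x+y=d_v(a+Qn),\qquad xy=d_{v'}an,
\end{equation}
where $v<v'$ and $Q=Q_{v,v'}$.

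\subsection{Statement of the structure theorem}

The structure theorem provides a function $F(\rho,\lambda)$. It measures the presence of the color $k$ among the numbers $d_vz$ with $z\equiv\rho$ and $\log(d_vz)\approx\lambda$. There is one such function for each pair of levels and each color.

\begin{theorem}[Structure theorem]\label{structure}
For $v<v'$ in $[L]$ and $k\in[r]$, there is a function $F=F_{v,v',k}\colon\Z/q_{v'}\Z\times\R\to[0,1]$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $F(\rho,\cdot)$ is tame for every $\rho$.
\item If $a$ has the standard intensity, then
\[
\Prob\big(Y^9\le a\le X^{1/4},\ \chi(d_va)=k,\ F(a,\log d_va)<\eta\big)\ll\eta .
\]
\end{enumerate}
\end{theorem}

We construct these functions in Section~\ref{secstructure}. The next theorem says that they may be used in place of the color of $x+y$.

\begin{theorem}[The ``random'' component]\label{random}
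Let $F=F_{v,v',k}$ be the function constructed in Section~\ref{secstructure}, and let $Q=Q_{v,v'}$. Let $\kappa_0\le\kappa\le r^{-30}$. Let $a$ and $n$ be independent, with intensities $\theta_0$ and $\kappa\1_{(P_0,P_1]}+\1_{(P_2,X]}$. Let $T\ge Y^{10}$, and let $h,g\colon\N\to[0,1]$ be supported on $[Y^9,T]$ and $[T^{20},X^{1/4}]$ respectively. Then
\[
\E\,h(a)g(an)F(a+Qn,\log d_vQn)\le\frac1\eta\Big(\E\,h(a)g(an)\1_{\chi(d_v(a+Qn))=k}+3\delta\Big).
\]
\end{theorem}

\subsection{A random array}

Take independent random integers as follows:
\begin{itemize}
\item $\sigma_0$, of intensity $\1_{(w,P_2]}$;
\item $\sigma_1,\dots,\sigma_m$, of intensity $\kappa_0\1_{(P_0,P_1]}$;
\item $u_{b,i}$ for $b,i\in[m]$, of intensity $\1_{(P_2,X]}$.
\end{itemize}
Given levels $v_1<\dots<v_m$, define
\begin{equation}\label{array}
a_{b,i}=\sigma_0\sigma_1\cdots\sigma_b\cdot u_{b,i}\prod_{b'<b}\prod_{j\in[m]}u_{b',j},\qquad z_{b,i}=d_{v_i}a_{b,i}.
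\end{equation}
Put $\rho_{b,i}=a_{b,i}\bmod q$ and $\lambda_{b,i}=\log z_{b,i}$. For $b<B$ and $i<i'$, we will try $x=z_{b,i}$ and $xy=z_{B,i'}$. The residue of $(x+y)/d_{v_i}$ is then
\[
\rho_{b,i}^{B,i'}=\rho_{b,i}+Q_{v_i,v_{i'}}\,\rho_{B,i'}\,\rho_{b,i}^{-1}.
\]

Let $\mathcal D$ be the box of all $\lambda\in\R^J$ with $\epsilon\Lambda_b\le\lambda_{b,i}\le\Lambda_b$ for all $b,i$. Put
\[
\psi(t)=1-(1-t)^{\lceil\eta^{-2}\rceil},\qquad \pi_{v,k}(\rho,\lambda)=\prod_{v<v'\le L}\psi\big(F_{v,v',k}(\rho,\lambda)\big).
\]
The polynomial $\psi$ is a substitute for a threshold. On $[0,1]$ it satisfies
\begin{equation}\label{psi}
\psi(t)\le2\eta^{-2}t\qquad\text{and}\qquad 1-\psi(t)\le\1_{t<\eta}+\eta .
\end{equation}
Given sets of colors $C_{B,i}\subseteq[r]$, define
\begin{multline}\label{Psi}
\Psi(\rho,\lambda)=\1_{\mathcal D}(\lambda)\prod_{B,i}\bigg[\prod_{k\notin C_{B,i}}\big(1-\pi_{v_i,k}(\rho_{B,i},\lambda_{B,i})\big)\\
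\times\prod_{k\in C_{B,i}}\ \prod_{b<B,\ i'>i}\psi\Big(F_{v_i,v_{i'},k}\big(\rho_{b,i}^{B,i'},\lambda_{B,i'}-\lambda_{b,i}\big)\Big)\bigg].
\end{multline}
Informally, $\Psi$ detects that every color present near $z_{B,i}$ is also present near each of the sums attached to the pairs $(z_{b,i},z_{B,i'})$.

\begin{theorem}[The ``structured'' component]\label{structured}
There are levels $v_1<\dots<v_m$ and sets $C_{B,i}\subseteq[r]$ for which the array \eqref{array} satisfies $\E\,\Psi(\rho,\lambda)\ge\exp(-O(r^{23}))$.
\end{theorem}

\subsection{Deduction of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main} assuming Theorems~\ref{structure}, \ref{random} and \ref{structured}]
The lower bound is Example~\ref{lower}. Suppose that $\chi$ has no monochromatic set $\{x,x+y,xy\}$ with $y>x>2$. Choose levels and sets $C_{B,i}$ by Theorem~\ref{structured}.

When $\lambda\in\mathcal D$, all the $z_{b,i}$ lie in $[N]$. For each color and each $B$, mark the entry $(B,i)$ of that color with the largest $i$. For each color and each $i$, mark the entry $(b,i)$ of that color with the smallest $b$. At most $2rm<m^2$ entries are marked. An unmarked entry $(B,i)$ yields $b<B$, $i'>i$ and $k$ with
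\[
\chi(z_{b,i})=\chi(z_{B,i})=\chi(z_{B,i'})=k .
\]
Either $k\notin C_{B,i}$ or $k\in C_{B,i}$. Keeping only the corresponding factor of \eqref{Psi}, we see that $\Psi$ is at most the sum of the $O(rJ^2)$ random variables
\begin{align}
&\1_{\mathcal D}\cdot\1_{\chi(z_{B,i})=k}\,\big(1-\pi_{v_i,k}(\rho_{B,i},\lambda_{B,i})\big),\label{first}\\
&\1_{\mathcal D}\cdot\1_{\chi(z_{b,i})=\chi(z_{B,i'})=k}\ \psi\Big(F_{v_i,v_{i'},k}\big(\rho_{b,i}^{B,i'},\lambda_{B,i'}-\lambda_{b,i}\big)\Big).\label{second}
\end{align}

The intensity of $a_{b,i}$ equals $\theta_0$, except on two ranges. It is $1+b\kappa_0\le1+r^{-30}$ on $(P_0,P_1]$, and it lies in $[1,J]$ on $(P_2,X]$. The sums of $1/\ell$ over these ranges are $r^{60}+o(1)$ and $O(r^{21})$. So Lemma~\ref{poisson}(ii) lets us replace this intensity by $\theta_0$, at the cost of a square root and a factor $\exp(O(r^{25}))$. On $\mathcal D$ we have $Y^9\le a_{B,i}\le X^{1/4}$. By \eqref{psi} and Theorem~\ref{structure}(ii), the mean of \eqref{first} is therefore at most $\exp(O(r^{25}))(L\eta)^{1/2}$.

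For \eqref{second}, put $v=v_i$, $v'=v_{i'}$, $a=a_{b,i}$, $n=a_{B,i'}/a_{b,i}$ and $T=e^{\Lambda_b}$. The integers $a$ and $n$ are independent. The intensity of $n$ is $\kappa=(B-b)\kappa_0$ on $(P_0,P_1]$, lies in $[1,J]$ on $(P_2,X]$, and vanishes elsewhere. At the same cost as before, we may pass to the intensities of Theorem~\ref{random}.

On $\mathcal D$ we have $a\in[Y^9,T]$ and $an\in[T^{20},X^{1/4}]$. Let $h$ and $g$ be the indicator functions of the parts of these ranges where $\chi(d_va)=k$ and $\chi(d_{v'}an)=k$ respectively. The argument of $F$ in \eqref{second} is $(a+Qn,\log d_vQn)$. By \eqref{shape} and our assumption, the expectation on the right of Theorem~\ref{random} vanishes. Using \eqref{psi}, the mean of \eqref{second} is at most $\exp(O(r^{25}))(\eta^{-3}\delta)^{1/2}$.

Altogether $\E\Psi\le\exp(-r^{26}/3)$, which contradicts Theorem~\ref{structured}.
\end{proof}

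\section{Proof of the structure theorem}\label{secstructure}

In this section and the next, fix $v<v'$ and $k$, and write
\[
q'=q_{v'},\qquad Q=Q_{v,v'},\qquad f(z)=\1_{\chi(d_vz)=k}.
\]
For $j\ge0$ put $H_j=qP^j$. A \emph{$j$-interval} is an interval $[iH_j,(i+1)H_j)$ with $i\in\Z$. A \emph{$j$-cell} is its intersection with a residue class modulo $q'$. Let $E_jf(z)$ be the average of $f$ over the $j$-cell containing $z$.

Let $H_*$ be the least $H_j$ that is $\ge Y$, and let $X_*$ be the least multiple of $H_*$ exceeding $X^{1/2}$. Let $\rho\in\Z/q'\Z$ and let $z\in[H_*,X_*)$ be real. Set $G(\rho,\log d_vz)=1$ if the following holds for every $j$ with $H_*\le H_j\le z$: the function $f$ has average at least $\eta$ on the cell formed by $\rho$ and the $j$-interval containing $z$. All other values of $G$ are $0$.

Fix $\rho$ and suppress it from the notation. The function $G$ is supported in $[2,\Lambda-2]$ and jumps only where $z$ is a multiple of $H_*$. Hence $\widehat G(\tau)=\int G(\lambda)e(-\tau\lambda)\,d\lambda$ satisfies
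\begin{equation}\label{Ghat}
|\widehat G(\tau)|\ll\min(\Lambda,X/|\tau|),\qquad |\widehat G'(\tau)|\ll\Lambda^2,\qquad \int|\widehat G|^2\le\Lambda .
\end{equation}
It follows that the set $\{\tau:|\widehat G(\tau)|\ge\delta_1\Lambda\}$ lies within distance $\delta_1/\Lambda$ of some points $\tau_1,\dots,\tau_d$, with $d\ll\delta_1^{-3}$. Let
\[
\mathcal B=\{u\in[-1,1]:\|\tau_iu\|\le\delta_1\text{ for all }i\},\qquad \mu=\1_{\mathcal B}/|\mathcal B|,\qquad F=G*\mu*\mu .
\]
By the pigeonhole principle, $1/|\mathcal B|\le\lceil1/\delta_1\rceil^d\le\exp\exp(O(r^{62}))$. Clearly $0\le F\le1$.

We record two further properties. First, $|1-\widehat\mu(\tau)^2|\ll\delta_1$ wherever $|\widehat G(\tau)|\ge\delta_1\Lambda$, so
\begin{equation}\label{uniform}
\|\widehat G-\widehat F\|_\infty\ll\delta_1\Lambda .
\end{equation}
Second, $G$ has $O(z/Y)$ jumps within distance $2$ of $\log d_vz$, so
\begin{equation}\label{lip}
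|F'(\log d_vz)|\ll\frac{z}{Y|\mathcal B|}\le zY^{-1+o(1)}\qquad\text{almost everywhere.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{structure}]
By \eqref{Ghat} and Plancherel's theorem, $\|F\|_*\ll\Lambda\int|\widehat\mu|^2=\Lambda/|\mathcal B|$. This gives (i).

For (ii), recall \eqref{standard} and note that $\varphi(q')/q'\asymp1/\log w$. So it suffices to show, for each class $\rho$, that the exceptional integers $a\equiv\rho$ satisfy $\sum1/a\ll\eta\Lambda/q'$.

Suppose first that $f(a)=1$ and $G(\log d_va)=0$. Then $a$ lies in a $j$-cell on which $f$ has average less than $\eta$, where $H_*\le H_j\le a$. The maximal such cells are disjoint and lie in $[Y,X]$. On each of them $1/a$ varies by a factor of at most $2$. So these integers contribute $O(\eta\Lambda/q')$.

Next, let $\mathcal Z=\{\lambda:G(\lambda)=1,\ F(\lambda)<2\eta\}$. As $\mu$ is even and $\1_{\mathcal Z}*\mu$ is supported in $[0,\Lambda]$,
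\[
|\mathcal Z|^2/\Lambda\le\|\1_{\mathcal Z}*\mu\|_2^2=\langle\1_{\mathcal Z},\1_{\mathcal Z}*\mu*\mu\rangle\le\langle\1_{\mathcal Z},F\rangle\le2\eta|\mathcal Z| .
\]
Hence $|\mathcal Z|\le2\eta\Lambda$. Suppose that $G(\log d_va)=1$ and $F(\log d_va)<\eta$. By \eqref{lip}, the map $z\mapsto\log d_vz$ sends the interval $[iq',(i+1)q')$ containing $a$ into $\mathcal Z$. Its image has length $\gg q'/a$, and these images are disjoint for different $a\equiv\rho$. So these integers also contribute $O(\eta\Lambda/q')$.
\end{proof}

\section{Controlling the ``random'' component}

We keep the notation of Theorem~\ref{random} and of Section~\ref{secstructure}. We may assume that $T^{20}\le X^{1/4}$. The plan is to replace $f$ first by its local averages, then by $G$, and finally by $F$.

\subsection{An exponentially precise van der Corput inequality}

Let $p,p',a_0,n_0$ be independent random integers with the following intensities. Note that $p$ and $p'$ are products of primes, not single primes.
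\begin{itemize}
\item $p$ and $p'$ have intensity $\frac{\kappa}{1+\kappa}\1_{(P_0,P_1]}$.
\item $a_0$ has intensity $\frac1{1+\kappa}$ on $(P_0,P_1]$ and $\theta_0$ elsewhere.
\item $n_0$ has intensity $\theta_1=\frac{\kappa^2}{1+\kappa}\1_{(P_0,P_1]}+\1_{(P_2,X]}$.
\end{itemize}
Call the pair $(p,p')$ \emph{admissible} if $p$ and $p'$ are coprime and lie in $\mathcal R$.

\begin{lemma}\label{vdc}
For every $\Phi\colon\N^2\to[-1,1]$,
\[
|\E\,\Phi(a,n)g(an)|^2\le\delta^3+\E_{p,p',a_0}\1_{(p,p')\text{ admissible}}\,\big|\E_{n_0}\Phi(pa_0,p'n_0)\Phi(p'a_0,pn_0)\big| .
\]
\end{lemma}

\begin{proof}
Condition on the product $an$ and on the parts of $a$ and $n$ composed of primes outside $(P_0,P_1]$. Each prime factor of $an$ in $(P_0,P_1]$, counted with multiplicity, then belongs to $a$ with probability $1/(1+\kappa)$, independently of the others. Let $(a',n')$ be a conditionally independent copy of $(a,n)$. By Cauchy--Schwarz, the left-hand side is at most $\E\,\Phi(a,n)\Phi(a',n')$.

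Sort these prime factors into four classes, according to where they go in the two copies. By Poisson thinning, $(a,n,a',n')$ has the same law as $(pa_0,p'n_0,p'a_0,pn_0)$.

It remains to bound the probability that $(p,p')$ is not admissible. The events $p>P$ and $(p,p')>1$ have negligible probability, by Lemma~\ref{poisson}(iii) and the bound $\sum_{\ell>P_0}\ell^{-2}\ll1/P_0$. If $p<P_0^{s^2}$, then $p$ has no prime factor in $(P_0^{s^2},P_1]$. This has probability at most $\exp(-\kappa_0r^{60}/4)\le\delta^4$.
\end{proof}

We will use two facts about these variables. First, $\Prob(p=z)\le1/z$ by Lemma~\ref{poisson}(i). Second, put
\[
V=\prod_{w<\ell\le P_2}\Big(1-\frac{1-\theta_1(\ell)}\ell\Big),\qquad \nu(n)=\frac1V\prod_{\ell\mid n,\ w<\ell\le P_2}\theta_1(\ell).
\]
Then $\nu$ has mean $1$, and $0\le\nu\le1/V\ll\Lambda$. The non-squarefree integers in the support of $\nu$ that are coprime to $W$ contribute negligibly. So for bounded $\Theta$ supported on $[1,X]$,
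\begin{equation}\label{nlaw}
\E\,\Theta(n_0)=\frac{\varpi}{\Lambda}\sum_{(n,W)=1}\frac{\nu(n)\Theta(n)}n+\nego,\qquad\text{where }\varpi=\Lambda Ve^{-|\theta_1|}\asymp\log w .
\end{equation}

\subsection{Two lemmas on frequencies}

For an admissible pair $(p,p')$ and $\alpha,\beta\in\T=\R/\Z$, write
\[
\Delta_{p,p'}(\alpha,\beta)=(p^2-p'^2)(p'\alpha-p\beta).
\]

\begin{lemma}\label{fourier}
Let $(p,p')$ be admissible, let $U,U'\colon\Z\to\R$ be finitely supported, and let $I$ be an interval of $M>2P^2$ integers. Then
\begin{multline*}
\frac1M\sum_{a\in I}pp'\Big|\sum_nU(pa+p'n)U'(p'a+pn)\Big|^2\\
\ll\iint_{\|\Delta_{p,p'}(\alpha,\beta)\|\le P^2/M}|\widehat U(\alpha)|^2|\widehat{U'}(\beta)|^2\,d\alpha\,d\beta .
\end{multline*}
\end{lemma}

\begin{proof}
Put $D=p^2-p'^2$, which is coprime to $pp'$. The pairs $(pa+p'n,p'a+pn)$ with $n\in\Z$ are exactly the integer solutions $(z,z')$ of $pz-p'z'=Da$. So the sum over $n$ equals
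\[
\int_\T\widehat U(p\theta)\overline{\widehat{U'}(p'\theta)}\,e(Da\theta)\,d\theta .
\]
Majorize $\1_I$ by a non-negative function whose Fourier transform is $O(M)$ and is supported within $1/M$ of $0$. Expand the square, and apply the AM--GM inequality to the two factors $|\widehat U(p\theta)\widehat{U'}(p'\theta')|$ and $|\widehat U(p\theta')\widehat{U'}(p'\theta)|$. The left-hand side of the lemma is then
\[
\ll pp'\iint_{\|D(\theta-\theta')\|\le1/M}|\widehat U(p\theta)|^2|\widehat{U'}(p'\theta')|^2\,d\theta\,d\theta' .
\]
Substitute $\alpha=p\theta$ and $\beta=p'\theta'$. Each $(\alpha,\beta)$ has $pp'$ preimages, on which $D(\theta-\theta')$ runs once through a coset of $\frac1{pp'}\Z/\Z$. Hence at most one preimage lies in the region of integration. If one does, multiplying by $pp'$ gives $\|\Delta_{p,p'}(\alpha,\beta)\|\le P^2/M$.
\end{proof}

Put $Q_1=QW$ and $q_*=q'/Q_1$. By \eqref{div}, $(Q_1W)^3$ divides $q_*$.

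\begin{lemma}\label{dioph}
Let $M\ge P^{30}$ and $\alpha,\beta\in\T$. Suppose that $\alpha$ is at distance more than $P^9/M$ from $q_*^{-1}\Z$. Restrict $p,p'\in\mathcal R$ to given residue classes modulo $Q_1$. Then
\[
\sum_{\|\Delta_{p,p'}(\alpha,\beta)\|\le P^2/M}\frac1{pp'}\ll\frac{\Omega^2}{w\,\varphi(Q_1)^2}.
\]
\end{lemma}

\begin{proof}
If each $p'$ occurs with at most three values of $p$, the sum is $O(\Omega/P_0)$, which is acceptable. Otherwise, some $p'$ occurs with four values of $p$. As a polynomial in $p$, the expression $\Delta_{p,p'}(\alpha,\beta)$ is a cubic with top coefficients $-\beta$ and $p'\alpha$. Cramer's rule gives an integer $1\le t\le P^6$, the absolute value of a Vandermonde determinant, with $\|t\beta\|,\|tp'\alpha\|\ll P^8/M$.

Thus $\alpha$ and $\beta$ lie within $O(P^8/M)$ of rationals $\alpha_0$ and $\beta_0$, with denominators at most $P^7$ and $P^6$. As $M\ge P^{30}$, every pair in the sum satisfies $\Delta_{p,p'}(\alpha_0,\beta_0)\in\Z$.

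By hypothesis, the denominator of $\alpha_0$ does not divide $q_*$. So there is a prime power $\ell^k\nmid q_*$ that exactly divides the least common denominator of $\alpha_0$ and $\beta_0$. Then
\[
(p-p')(p+p')(Ap'-Bp)\equiv0\pmod{\ell^k},
\]
where $A$ and $B$ are fixed and not both divisible by $\ell$. One of the three factors is divisible by $\ell^{\lceil k/3\rceil}$. In each case, one of $p,p'$ determines the other modulo $\ell^{\lceil k/3\rceil}$.

It suffices to show that this extra congruence improves the bound $\Omega/\varphi(Q_1)$ of \eqref{BT} by a factor $O(1/w)$. There are three cases.
\begin{itemize}
\item If $\ell>P_0$, the sum of $1/z$ over $z\in\mathcal R$ in one class modulo $\ell$ is $O(\Lambda/P_0)$, which is more than enough.
\item If $w<\ell\le P_0$, apply \eqref{BT} with modulus $Q_1\ell$.
\item If $\ell\le w$, then $\lceil k/3\rceil\ge v_\ell(Q_1W)$. Apply \eqref{BT} with modulus $Q_1\ell^{v_\ell(W)}$, and note that $\ell^{v_\ell(W)}\ge\ell^{\lfloor w/\ell\rfloor}\ge w/2$.\qedhere
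\end{itemize}
\end{proof}

\subsection{Passing to local averages}

Put $j(a)=\lfloor\log a/\log P\rfloor$.

\begin{proposition}\label{additive}
We have $\big|\E\,h(a)g(an)\,(f-E_{j(a)+2}f)(a+Qn)\big|\le\delta$.
\end{proposition}

\begin{proof}
Call the $(j(T)+3)$-intervals \emph{top intervals}; their length is at most $T^2$. Let $\mathcal S$ be a union of top intervals with $[T^{19},X^{1/2}]\subseteq\mathcal S\subseteq[T^{18},2X^{1/2}]$. If $h(a)g(an)\ne0$, then $a+Qn\in\mathcal S$. So we may apply Lemma~\ref{vdc} with
\[
\Phi(a,n)=h(a)f_{j(a)}(a+Qn),\qquad\text{where } f_j=(f-E_{j+2}f)\1_{\mathcal S}.
\]
For admissible $(p,p')$, only $a_0\in[Y^8,T]$ contributes. If $j(a_0)=j_0$, then $j(pa_0)$ and $j(p'a_0)$ lie in $\{j_0,j_0+1\}$. There are four possibilities, and we treat them separately. So fix $\iota,\iota'\in\{0,1\}$. For $a$ in the \emph{block} $[P^{j_0},P^{j_0+1})$, put $j=j_0+\iota$, $j'=j_0+\iota'$ and
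\[
c(a)=\E_{n_0}f_j(pa+Qp'n_0)f_{j'}(p'a+Qpn_0).
\]
Only $n_0\in[T^{17},X]$ contributes here. The intensity of $a_0$ differs from $\theta_0$ by at most $r^{-30}$, and only on $(P_0,P_1]$. By Lemma~\ref{poisson}(ii) and \eqref{standard}, it therefore suffices to prove that
\begin{equation}\label{goal}
\E_{p,p'}\1_{(p,p')\text{ admissible}}\ \frac1\Lambda\sum_a\frac{|c(a)|}a\ll w^{-1/10},
\end{equation}
where $a$ runs over the blocks that meet $[Y^8,T]$.

\medskip\noindent\emph{Step 1: removing the weight $\nu$.}
Write $c(a)$ using \eqref{nlaw}, and let $c^\flat(a)$ be the main term with $\nu$ replaced by $1$. Fix an admissible pair and a block. Let $\sigma(a)$ be the sign of $c(a)$ on the block, and $0$ off it. Up to a negligible error, $\Lambda^{-1}\sum_a\sigma(a)(c(a)-c^\flat(a))/a$ equals
\begin{equation}\label{err}
\frac{\varpi}{\Lambda^2}\sum_a\sum_{(n,W)=1}\frac{\nu(n)-1}{an}\,\sigma(a)f_j(pa+Qp'n)f_{j'}(p'a+Qpn).
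\end{equation}
Shift $(a,n)$ by
\[
W\big(t_1(0,1)+t_2(Qp',-p)+t_3(Qp,-p')\big)
\]
and average over $t_1,t_2,t_3\in[1,P_0]$. These shifts have size $Y^{o(1)}$, so their effect on the weight $1/(an)$ is negligible. The last three factors in \eqref{err} do not depend on $t_1$, $t_2$ and $t_3$ respectively. Apply the Gowers--Cauchy--Schwarz inequality \cite[Appendix~B]{GT10} in these variables, and then H\"older's inequality in $n$. This shows that \eqref{err} is $\ll\varpi(\log P/\Lambda)\,\mathcal E^{1/8}+\nego$, where
\[
\mathcal E=\E_{t^0,t^1}\frac1\Lambda\sum_{T^{16}\le n\le X}\frac1n\prod_{\omega\in\{0,1\}^3}\big(\nu(n+Wk_\omega)-1\big),\qquad k_\omega=t_1^{\omega_1}-pt_2^{\omega_2}-p't_3^{\omega_3}.
\]

Let $\Pi$ be the product of the differences $k_\omega-k_{\omega'}$ over $\omega\ne\omega'$. The event $\Pi=0$ has probability $O(1/P_0)$ and contributes negligibly. Suppose that $\Pi\ne0$, and put $\Sigma=\sum_{\ell>w,\ \ell\mid\Pi}1/\ell$. By Lemma~\ref{sieve}, the mean over $n$ of any subproduct $\prod_\omega\nu(n+Wk_\omega)$ is a product of local factors, up to a negligible error. The factor at $\ell$ is $1+O(\ell^{-2})$ if $\ell\nmid\Pi$, and $1+O(\ell^{-1})$ in any case. Since $|\Pi|\le X$, we have $\Sigma\le\log\log\log X+O(1)\ll\log r$. So the mean is $1+O(r^{O(1)}(\Sigma+1/w))$.

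For $w<\ell\le P_0$ we have $\ell\nmid pp'$, so $\ell$ divides $\Pi$ with probability $O(1/\ell)$. The primes above $P_0$ contribute $O(\Lambda/P_0)$ to $\Sigma$. Hence $\E\,\Sigma\1_{\Pi\ne0}\ll1/w$. Expanding the product in $\mathcal E$, the main terms cancel, and $\mathcal E\ll r^{O(1)}/w$.

There are $O(\Lambda/\log P)$ blocks, so the total error is $O(r^{O(1)}w^{-1/8})$. By Cauchy--Schwarz and the bound $\Prob(p=z)\le1/z$, the estimate \eqref{goal} now follows from
\begin{equation}\label{goal2}
\sum_{(p,p')\text{ admissible}}\frac1{pp'}\cdot\frac1\Lambda\sum_a\frac{|c^\flat(a)|^2}a\ll w^{-1/2}.
\end{equation}

\medskip\noindent\emph{Step 2: reduction to major arcs.}
For $z\in\mathcal S$, let $\varrho(z)$ be the reciprocal of the left endpoint of the top interval containing $z$, and put $\varrho=0$ off $\mathcal S$. For a function $\phi$ on $\Z$ and $0\le c<Q_1$, write
\[
\|\phi\|_\varrho^2=\frac1\Lambda\sum_z\phi(z)^2\varrho(z),\qquad U_c[\phi](z)=\Big(\frac{Q_1}\Lambda\Big)^{1/2}(\phi\varrho^{1/2})(c+Q_1z).
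\]
Then $\E_c\|U_c[\phi]\|_2^2=\|\phi\|_\varrho^2$. If $\phi$ is bounded, then $\|U_c[\phi]\|_2\ll1$ for every $c$.

In the sum defining $c^\flat(a)$, we have
\[
\frac1n=\big(1+O(1/Y)\big)\,Q\sqrt{pp'}\,\varrho(pa+Qp'n)^{1/2}\varrho(p'a+Qpn)^{1/2}.
\]
Write $a=e+Q_1a_1$ and $n=e'+Wn_1$, with $0\le e<Q_1$ and $0\le e'<W$. Up to a negligible error,
\[
c^\flat(a)=\frac\varpi W\sum_{(e',W)=1}\sqrt{pp'}\sum_{n_1}U(pa_1+p'n_1)U'(p'a_1+pn_1).
\]
Here $U$ and $U'$ are translates of $U_{c_1}[f_j]$ and $U_{c_2}[f_{j'}]$, where
\[
c_1\equiv pe+Qp'e',\qquad c_2\equiv p'e+Qpe'\pmod{Q_1}.
\]

For the block with index $j_0$, take $M=P^{j_0-1}$ and cover the range of $a_1$ by intervals $[iM,(i+1)M)$ with $i\ge1$. Apply Cauchy--Schwarz in $e'$, and then Lemma~\ref{fourier} on each interval. Next, split the sum over $(p,p')$ into residue classes modulo $Q_1$. Within a pair of classes, $c_1$ and $c_2$ depend only on $e$ and $e'$, and $c_1$ is uniformly distributed as $e$ varies. Put
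\[
\mathfrak M=\{\alpha\in\T:\operatorname{dist}(\alpha,q_*^{-1}\Z)\le P^{10-j_0}\}.
\]
We use \eqref{BT} for $\alpha\in\mathfrak M$, and Lemma~\ref{dioph} for $\alpha\notin\mathfrak M$. The contribution of the block to \eqref{goal2} is then
\begin{equation}\label{block}
\ll\frac{\log P}\Lambda\,\varpi^2\Omega^2\Big(\frac1w+\E_c\int_{\mathfrak M}\big|\widehat{U_c[f_j]}(\alpha)\big|^2\,d\alpha\Big).
\end{equation}

\medskip\noindent\emph{Step 3: the major arcs.}
On $\mathcal S$ we have $f_j=\phi_1+\phi_2$, where $\phi_1=f-E_{j_0-12}f$ and $\phi_2=E_{j_0-12}f-E_{j+2}f$.

The weight $\varrho$ is constant on cells. So $\Z$ is partitioned into progressions of difference $q_*$, each with $K=H_{j_0-12}/q'$ terms, on each of which $U_c[\phi_1]$ has sum zero. Let $\zeta\in\ell^2(\Z)$ have Fourier support in $\mathfrak M$. Then
\[
\|\zeta(\cdot+q_*)-\zeta\|_2\ll q_*P^{10-j_0}\|\zeta\|_2 .
\]
Hence $\zeta$ differs from its averages over these progressions by $O(Kq_*P^{10-j_0})\|\zeta\|_2=O(\|\zeta\|_2/P)$ in norm. By duality, $\int_{\mathfrak M}|\widehat{U_c[\phi_1]}|^2\ll P^{-2}$.

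The operators $E_j$ that occur are nested orthogonal projections for $\|\cdot\|_\varrho$. Therefore the sum of $\|\phi_2\|_\varrho^2$ over all blocks is at most $15\|f\|_\varrho^2\ll1$. Summing \eqref{block} over the blocks gives
\[
\ll\varpi^2\Omega^2\Big(\frac1w+\frac{\log P}\Lambda\Big)\ll\frac{\varpi^2\Omega^2}w\ll w^{-1/2}.
\]
This proves \eqref{goal2}.
\end{proof}

\subsection{Passing to the tame function}

\begin{proposition}\label{archimedean}
We have $\big|\E\,h(a)g(an)\,(G-F)(a+Qn,\log d_vQn)\big|\le\delta$.
\end{proposition}

\begin{proof}
Put $A=G-F$, and apply Lemma~\ref{vdc} with $\Phi(a,n)=h(a)A(a+Qn,\log d_vQn)$. Fix $a_0$ and an admissible pair. On the residue class $n_0\equiv e\pmod q$, we have to average the function
\[
\Theta(n)=A(\rho_1,\log d_vQp'n)\,A(\rho_2,\log d_vQpn),
\]
where $\rho_1=pa_0+Qp'e$ and $\rho_2=p'a_0+Qpe$. This function is supported on $[Y^{9/10},X]$.

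Cut this range into intervals of length $Y^{1/2}$. The jumps of $\Theta$ coming from either factor are at least $Y^{1-o(1)}$ apart, so a negligible proportion of the intervals contains a jump. On the other intervals $\Theta$ varies negligibly, by \eqref{lip}. On each interval, $\nu$ has average $1+\nego$ in the class $e$, by Lemma~\ref{sieve}. Hence \eqref{nlaw} gives
\[
\big|\E_{n_0}\Phi(pa_0,p'n_0)\Phi(p'a_0,pn_0)\big|\ll\E_{e\in(\Z/q\Z)^\times}\big|C_{\rho_1,\rho_2}(\log p-\log p')\big|+\nego,
\]
where
\[
C_{\rho_1,\rho_2}(u)=\frac1\Lambda\int A(\rho_1,\lambda)A(\rho_2,\lambda+u)\,d\lambda .
\]

Write $C=C_{\rho_1,\rho_2}$. Since $|\widehat A|\le2|\widehat G|$, the bounds \eqref{Ghat} give $\|C\|_*\ll1$. So $C^2$ is tame. By \eqref{uniform} and Plancherel's theorem, $\int C^2\ll\delta_1^2\Lambda$.

Fix $a_0$, $e$ and $p'$. Then $\rho_1$ and $\rho_2$ depend only on $p$ modulo $q$. Applying Lemma~\ref{sampling} in each residue class and summing,
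\[
\sum_{p\in\mathcal R}\frac{C_{\rho_1,\rho_2}(\log p-\log p')^2}p\ll\frac{\delta_1^2\Lambda}{\log P_0}+\nego .
\]
Summing over $p'\in\mathcal R$ with weight $1/p'$ costs a factor $O(\Omega)$. By \eqref{sizes}, the result is at most $\delta^8$. So by Cauchy--Schwarz, the expectation on the right of Lemma~\ref{vdc} is $O(\delta^4)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{random}]
Suppose that $h(a)g(an)\ne0$, and put $j=j(a)+2$. Then $H_*\le H_j\le Qn$ and $H_j\ge Pa$. If $Qn$ and $a+Qn$ lie in the same $j$-interval, the definition of $G$ gives
\[
E_jf(a+Qn)\ge\eta\,G(a+Qn,\log d_vQn).
\]
Each value $z$ is taken by $n$ with probability at most $1/z$. So the two numbers lie in different $j$-intervals with probability $O(\Lambda/P)$, which is negligible. Combining this with Propositions~\ref{additive} and \ref{archimedean} completes the proof.
\end{proof}

\section{Controlling the ``structured'' component}

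We first bound the mean of $\Psi$ when the $\lambda_{b,i}$ are independent real variables and the $\rho_{b,i}$ are independent units. We then return to the integers.

\subsection{Choosing the sizes}

For $\lambda\in\R^J$ and $B\in[m]$, let $\mathcal F_B(\lambda)$ be the list of the numbers
\[
\lambda_{B,i'}\quad(i'\in[m])\qquad\text{and}\qquad\lambda_{B,i'}-\lambda_{b,i}\quad(b<B,\ i,i'\in[m]).
\]
The next lemma says that, for any coloring of $\R$, these $m$ lists are often all monochromatic. We allow fractional colorings.

\begin{lemma}\label{positions}
Let $p_1,\dots,p_R\colon\R\to[0,1]$ be measurable functions with sum $1$. If the $\lambda_{b,i}$ are independent and uniform in $[0,\Lambda_b]$, then
\[
\E_\lambda\sum_{\xi_1,\dots,\xi_m\in[R]}\ \prod_{B\in[m]}\ \prod_{t\in\mathcal F_B(\lambda)}p_{\xi_B}(t)\ge\gamma .
\]
\end{lemma}

\begin{proof}
Let $I$ be an interval of length $\Lambda_b$ and let $\phi\colon\R\to[0,1]$. We define $T_b(\phi,I)$ recursively. For $b=0$, we take $I$ to be a point and $T_0(\phi,I)$ to be the value of $\phi$ there. For $b\ge1$, put
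\begin{gather*}
T_b(\phi,I)=\sum_{\xi\in[R]}\E_{x_1,\dots,x_m\in I}\,\phi(x_1)\cdots\phi(x_m)\,\E_{I'}T_{b-1}(\phi_{\xi,x},I'),\\
\phi_{\xi,x}(y)=\phi(y)\prod_{i=1}^m\1_{y>x_i}\,p_\xi(y-x_i).
\end{gather*}
Here $I'$ is uniform among the pieces of the partition of $I$ into intervals of length $\Lambda_{b-1}$. For $b=1$, it is a uniform point of $I$.

Unfold $T_m(1,[0,\Lambda_m])$. It is an average over a final point $y$ and points $x_{b,i}$. Given $y$, the $x_{b,i}$ are independent, and each is uniform in an interval of length $\Lambda_b$ containing $y$. Put $\lambda_{b,i}=y-x_{b,i}$, so that $x_{b,i}-x_{B,i'}=\lambda_{B,i'}-\lambda_{b,i}$. The integrand vanishes unless all the $\lambda_{b,i}$ are positive, and it is at most the integrand in the lemma. So it suffices to show that
\begin{equation}\label{ind}
T_b(\phi,I)\ge(2R)^{-bm^3}\alpha^{1+bm}\qquad(0\le b\le m),
\end{equation}
where $\alpha$ is the mean of $\phi$ on $I$.

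This is clear for $b=0$ or $\alpha=0$. Otherwise, let $\mu$ be the probability measure on $I$ with density proportional to $\phi$. Let $\alpha_{\xi,x}$ be the mean of $\phi_{\xi,x}$ on $I$. By H\"older's inequality in $\xi$,
\begin{align*}
\sum_\xi\int\alpha_{\xi,x}\,d\mu^m(x)&=\alpha\int\sum_\xi\Big(\int_{x<y}p_\xi(y-x)\,d\mu(x)\Big)^md\mu(y)\\
&\ge\alpha R^{1-m}\int\mu(\{x<y\})^m\,d\mu(y)=\frac{\alpha R^{1-m}}{m+1}.
\end{align*}
Put $n=1+(b-1)m\le m^2$. The induction hypothesis and Jensen's inequality, applied in $I'$, $x$ and $\xi$, give
\begin{align*}
T_b(\phi,I)&\ge(2R)^{-(b-1)m^3}\alpha^m\sum_\xi\int\alpha_{\xi,x}^n\,d\mu^m(x)\\
&\ge(2R)^{-(b-1)m^3}\alpha^m\Big(\frac{\alpha R^{-m}}{m+1}\Big)^n .
\end{align*}
Since $m+1\le2^m$, this proves \eqref{ind}.
\end{proof}

\subsection{Choosing the residues}

Let $\mathbb U=(\Z/q\Z)^\times$, and put $\alpha=2^{-6rm^4}$ and $\beta=\alpha/(10J^2)$. It is essential that $\alpha$ does not depend on the number $L$ of levels.

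\begin{lemma}\label{residues}
Let $S_1,\dots,S_L\colon\mathbb U\to[0,1]$, and suppose that at least $L/2$ of these functions have mean at least $\alpha$. Then there are $v_1<\dots<v_m$ such that a proportion at least $\alpha^J/2$ of the tuples $(\rho_{b,i})\in\mathbb U^J$ satisfy both of the following.
\begin{enumerate}[label=(\roman*)]
\item $S_{v_i}(\rho_{b,i})\ge\beta$ for all $b,i$.
\item For all $b<B$ and $i<i'$, there is $\rho^*\in\mathbb U$ with $S_{v_i}(\rho^*)\ge\beta$ and $\rho^*\equiv\rho_{b,i}^{B,i'}\pmod{q_{v_{i'}}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $v$ \emph{large} if $S_v$ has mean at least $\alpha$. For large $v$, let $\mu_v$ be the probability measure on $\mathbb U$ proportional to $S_v$. Its density with respect to the uniform measure is at most $1/\alpha$. Let $\mu_{v,j}$ be its projection modulo $q_j$. Let $D_v(j)$ be the relative entropy of $\mu_{v,j}$ with respect to the uniform measure on units. Then
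\[
0\le D_v(1)\le\dots\le D_v(L)\le\log(1/\alpha).
\]

Put $\tau=1/(10J^2)$, and call $j\ge2$ \emph{unstable for $v$} if $D_v(j)-D_v(j-1)>\tau^2$. There are at most $\tau^{-2}\log(1/\alpha)\ll r^{13}$ such $j$. Since $L=r^{15}$, we can greedily choose large levels $v_1<\dots<v_m$ so that $v_{i'}$ is never unstable for $v_i$ when $i<i'$.

Choose the $\rho_{b,i}$ independently, with laws $\mu_{v_i}$. It suffices to show that (i) and (ii) then hold with probability at least $1/2$. We have $\mu_v(S_v<\beta)\le\tau$ for large $v$, so each instance of (i) fails with probability at most $\tau$.

For (ii), write $v=v_i$, $j=v_{i'}$ and $Q=Q_{v,j}$. Let $\mu^\flat$ be the measure on units modulo $q_j$ that projects to $\mu_{v,j-1}$ and is uniform on each fiber. By the chain rule, $D_v(j)-D_v(j-1)$ is the relative entropy of $\mu_{v,j}$ with respect to $\mu^\flat$. By Pinsker's inequality, these two measures are within $\tau$ in total variation.

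Fix a unit $\rho'$ and consider the map $\rho\mapsto\rho+Q\rho'\rho^{-1}$ on units modulo $q_j$. The difference of the images of $\rho_1$ and $\rho_2$ is $(\rho_1-\rho_2)(1-Q\rho'\rho_1^{-1}\rho_2^{-1})$, and the second factor is a unit. So the map is a permutation. By \eqref{div}, it preserves residues modulo $q_{j-1}$, and hence it preserves $\mu^\flat$.

It follows that the law of $\rho_{b,i}^{B,i'}$ modulo $q_j$ is within $2\tau$ of $\mu_{v,j}$. So each instance of (ii) fails with probability at most $3\tau$. The total probability of failure is at most $J\tau+3J^2\tau<1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{structured}}

\emph{The continuous model.} For $v\in[L]$ and $C\subseteq[r]$, put
\[
p_{v,C}(\rho,t)=\prod_{k\in C}\pi_{v,k}(\rho,t)\prod_{k\notin C}\big(1-\pi_{v,k}(\rho,t)\big).
\]
The sum of these functions over $C$ is $1$. Fix $\rho_1,\dots,\rho_L\in\mathbb U$. Apply Lemma~\ref{positions} to the $R=2^{rL}$ functions $t\mapsto\prod_vp_{v,C_v}(\rho_v,t)$, indexed by the tuples $(C_v)_{v\in[L]}$. Then average over $\rho_1,\dots,\rho_L$ independently. We obtain
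\[
\E_\lambda\sum_{\mathbf C}\prod_{v\in[L]}\E_{\rho\in\mathbb U}S_v^{\lambda,\mathbf C}(\rho)\ge\gamma,\qquad\text{where }S_v^{\lambda,\mathbf C}(\rho)=\prod_{B\in[m]}\prod_{t\in\mathcal F_B(\lambda)}p_{v,C^B_v}(\rho,t).
\]
Here $\mathbf C=(C_v^B)$ runs over the $R^m$ arrays of subsets of $[r]$.

The sum over $\mathbf C$ is at most $1$, and $\Prob(\lambda\notin\mathcal D)\le J\epsilon=\gamma/4$. So with probability at least $\gamma/2$, we have $\lambda\in\mathcal D$ and the sum is at least $\gamma/4$. For each such $\lambda$ there is a $\mathbf C$ with
\[
\prod_{v\in[L]}\E_\rho S_v^{\lambda,\mathbf C}(\rho)\ge\frac{\gamma}{4R^m}\ge R^{-3m^4}=\alpha^{L/2}.
\]
At least half of the factors are therefore $\ge\alpha$. Let $v_1<\dots<v_m$ be the levels given by Lemma~\ref{residues}, and put $C_{B,i}=C^B_{v_i}$.

We claim that if $(\rho_{b,i})$ satisfies (i) and (ii) of that lemma, then every factor in \eqref{Psi} is at least $\beta$. If $k\notin C_{B,i}$, then $1-\pi_{v_i,k}(\rho_{B,i},\lambda_{B,i})$ is one of the factors of $S_{v_i}(\rho_{B,i})$, so it is at least $\beta$. If $k\in C_{B,i}$, put $t=\lambda_{B,i'}-\lambda_{b,i}$. Since $F_{v_i,v_{i'},k}$ depends only on the residue modulo $q_{v_{i'}}$,
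\[
\psi\big(F_{v_i,v_{i'},k}(\rho_{b,i}^{B,i'},t)\big)=\psi\big(F_{v_i,v_{i'},k}(\rho^*,t)\big)\ge\pi_{v_i,k}(\rho^*,t)\ge S_{v_i}(\rho^*)\ge\beta .
\]
This proves the claim, and hence $\Psi\ge\beta^{rJ^2}$ for such residues.

There are at most $L^m2^{rJ}$ choices for the levels $v_i$ and the sets $C_{B,i}$. By the pigeonhole principle, one fixed choice satisfies
\begin{equation}\label{cont}
\int_{\R^J}\E_{\rho\in\mathbb U^J}\Psi(\rho,\lambda)\,d\lambda\ge\frac{\gamma\,\alpha^J\beta^{rJ^2}}{4L^m2^{rJ}}\prod_b\Lambda_b^m\ge e^{-O(r^{23})}\Lambda^J .
\end{equation}
The last step uses $\Lambda_b/\Lambda\ge e^{-O(r^{21})}$.

\medskip\noindent\emph{Returning to the integers.} By Lemma~\ref{poisson}(iii), we have $\sigma_0\cdots\sigma_m\le P_2^s$ with probability $1-\nego$. Fix such values of $\sigma_0,\dots,\sigma_m$.

Put $t_{b,i}=\log u_{b,i}$ and $c_{b,i}=u_{b,i}\bmod q$. By \eqref{array}, the map $c\mapsto\rho$ is a bijection of $\mathbb U^J$. The map $t\mapsto\lambda$ extends to a volume-preserving affine bijection of $\R^J$, given by
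\[
\lambda_{b,i}=t_{b,i}+\sum_{b'<b}\sum_jt_{b',j}+\log(d_{v_i}\sigma_0\cdots\sigma_b).
\]
The last term is at most $\log Y=\epsilon\Lambda_1/10$, and $m\sum_{b'<b}\Lambda_{b'}\le\epsilon\Lambda_b/50$. Induction on $b$ shows that $\lambda\in\mathcal D$ forces $t_{b,i}\in[\epsilon\Lambda_b/2,\Lambda_b]\subseteq[\log Y,\Lambda]$.

Let $\theta=\1_{(P_2,X]}$. Each $u_{b,i}$ takes every squarefree $P_2$-rough value $u\le X$ with probability $e^{-|\theta|}/u$. The non-squarefree values contribute negligibly.

Fix all the residues $c_{b,i}$ and all but one of the $t_{b,i}$. Each real argument in \eqref{Psi} is an affine function of the remaining variable, with slope $0$ or $\pm1$. So $\Psi$, as a function of that variable, is the indicator function of an interval times a function built from tame functions by products and complements. This function has degree $O(rJ^2L\eta^{-2})$ in the $F_{v,v',k}$ and is therefore tame.

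We may thus apply Lemma~\ref{sampling} with $A=P_2$ to the $J$ variables, one after another. Conditionally on $\sigma_0,\dots,\sigma_m$, this gives
\[
\E\,\Psi\ge\Big(e^{-|\theta|}\prod_{\ell\le P_2}\Big(1-\frac1\ell\Big)\Big)^J\int_{\R^J}\E_{\rho\in\mathbb U^J}\Psi(\rho,\lambda)\,d\lambda-\nego .
\]
By Mertens' theorem, the expression in parentheses is $\gg1/\Lambda$. Together with \eqref{cont}, this proves Theorem~\ref{structured}. \qed

\section{Open questions}

Example~\ref{lower} shows that Hindman's pattern also requires a doubly exponential range. Our argument does not control the color of $y$.

\begin{question}
Is there a constant $C$ such that, for large $r$ and $N\ge\exp\exp(r^C)$, every $r$-coloring of $[N]$ contains a monochromatic set $\{x,y,x+y,xy\}$?
\end{question}

For the pair, Example~\ref{lower} does not apply, and the gap left by \cite{GS25} remains.

\begin{question}
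Is $M(r)$ doubly exponential in a power of $r$?
\end{question}

\begin{question}
Is $\log\log M^*(r)=r^{1+o(1)}$?
\end{question}

\end{document}
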